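\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{assu}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title[Continuity of the Anderson transition]{Continuity of the Anderson transition for a class of random block band matrices}
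\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{15B52, 60B20, 82B44}
\keywords{Random band matrix, mobility edge, local law, delocalization, cavity equation}

\begin{abstract}
We study block band matrices on $\Z^d$, $d\ge1$, with a Gaussian on-site potential and an arbitrarily small density of off-band entries, which are present with probability of order $|j-k|^{-s}$, $d<s<2d$. We prove that the diagonal entries of the Green's function are H\"older continuous in the spectral parameter, in the sense of fractional moments, down to the optimal scale $\eta\gg N^{-1}$. This holds at every energy, for every block size and at every positive disorder. Consequently the Anderson transition is continuous: the order parameter $\E(\Im G_{aa}(E+\ii0))^{1/2}$ is H\"older continuous and vanishes at every mobility edge. Where it is positive, the spectrum is purely absolutely continuous and most eigenvectors spread over order $N$ sites. At all other energies they concentrate on $N^{1-c}$ sites. Mobility edges exist for Gaussian block band matrices with a large fixed block size.
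\end{abstract}

\maketitle

\section{Introduction}

A quantum particle in a disordered medium is expected to have two phases \cite{An}. In one of them the eigenvectors are localized, and in the other they spread over the whole sample. The energies that separate the phases are the \emph{mobility edges}. The phases are distinguished by the Green's function $G(z)=(H-z)^{-1}$, $z=E+\ii\eta$. As $\eta\downarrow0$, the typical size of the local density of states $\Im G_{aa}(z)$ stays positive in the delocalized phase and tends to zero in the localized one. Its limit is the order parameter of the transition. The scaling theory \cite{AALR,We} predicts that the transition is continuous, and eigenvectors at a mobility edge are predicted not to occupy a positive fraction of the sample \cite{EM}.

Random band matrices are a standard model for these questions. Bao and Erd\H{o}s \cite{BE} proved a local law down to $\eta\gg N^{-1}$, and deduced delocalization, for block band matrices of width $M\gg N^{6/7}$. The one-dimensional threshold $M\sim N^{1/2}$ has since been reached from both sides \cite{YY,ER,Dr}, and the critical window was analyzed in \cite{GR}. Higher dimensions were treated in \cite{DYYY2,DYYY3}, and power-law variance profiles in \cite{FYY}. For the Anderson model, localization at large disorder and at extreme energies is classical \cite{FS,AM}. The recent preprints \cite{OA3,OA2} give absolutely continuous spectrum at weak disorder for $d\ge3$ and pure point spectrum for $d=2$; see also \cite{YaY,Gao}.

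These results on delocalization require a wide band or weak disorder, and they do not reach a mobility edge. Mobility edges have been analyzed on trees \cite{AW,AL} and in models with a tree as local limit \cite{ABL,LL}, where the Green's function obeys an exact recursion \cite{AAT}. To our knowledge, continuity of the transition has not been proved for a random ergodic operator on $\Z^d$ with short loops. It was conceivable, for instance, that the order parameter jumps, or that the edge itself belongs to the delocalized phase.

In this paper we rule out both possibilities for band matrices with a sparse power-law tail. The band part is arbitrary, and no parameter is assumed to be large or small. The tail may have any positive density, and the mean number of nonzero entries per row stays finite. For $d\ge3$ the range $d<s<2d$ includes profiles with a finite second moment. We stress that the tail is needed: strictly finite range is not covered. The corresponding theorem for long-range percolation, in the same range of exponents, is due to Berger \cite{Be}, with power-law bounds by Hutchcroft \cite{Hu}. Their arguments use monotonicity in the edge set, which the Green's function lacks.

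\subsection{Matrix model}
Let $\Lambda=\{1,\dots,L\}^d$, $\X=\Lambda\times\{1,\dots,M\}$ and $N=|\X|=ML^d$. For $a\in\X$ let $j(a)\in\Lambda$ be the block containing $a$. We use the maximum norm on $\Z^d$. We consider the $N\times N$ matrix
\begin{equation}\label{model}
H=A+\lambda V+B,
\end{equation}
whose three terms are independent. The matrix $A$ is Hermitian. The matrix $V$ is diagonal, with i.i.d.\ standard Gaussian entries $V_a$. The matrix $B$ is real symmetric with zero diagonal, and its entries are independent up to symmetry. The entry $B_{ab}$ is a standard Gaussian with probability
\begin{equation}\label{profile}
p_{ab}=\frac{\varepsilon}{M}\big(1+|j(a)-j(b)|\big)^{-s},
\end{equation}
and is zero otherwise. The same formulas define an operator $\bH$ on $\ell^2(\Z^d\times\{1,\dots,M\})$, of which $H$ is a restriction. Its Green's function is denoted by $\bG$.

\subsection{Assumptions and main results}
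The following assumption is in force throughout.

\begin{assu}[On the parameters]
We have $d\ge1$, $d<s<2d$, $0<\varepsilon\le1$ and $\lambda>0$.
\end{assu}

Our first result needs no assumption on $A$.

\begin{thm}[Local law at all energies]\label{thm:local}
There are $c=c(d,s)>0$ and $C=C(d,s,\varepsilon,\lambda)$, locally bounded in $\lambda>0$, such that for all $A$, $M$, $L$ and all $z,z'$ with $\Im z,\Im z'\ge\eta>0$,
\begin{equation}\label{local}
\frac1N\sum_{a}\E|G_{aa}(z)-G_{aa}(z')|^{1/2}\le C\big(|z-z'|^c+(N\eta)^{-c}\big).
\end{equation}
\end{thm}

In infinite volume we require homogeneity.

\begin{assu}[On $A$]\label{assu:A}
The law of $A$ is invariant and ergodic under the shifts of $\Z^d$. The entry $A_{ab}$ vanishes when $|j(a)-j(b)|$ exceeds a fixed constant. The graph of nonzero entries of $A$ is almost surely connected.
\end{assu}

\begin{exa}\label{exa}
Let $\Delta$ be the lattice Laplacian. The choice $M=1$, $A=-\Delta$ gives the Anderson model with sparse long bonds. The \emph{Gaussian block band matrix}, as in \cite{BE}, has centered Gaussian entries, independent up to Hermitian symmetry, with $\E|A_{ab}|^2=M^{-1}(I+\beta\Delta)_{j(a)j(b)}$ and $0<\beta<1/(4d)$.
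\end{exa}

Under Assumption \ref{assu:A}, $\bH$ is almost surely essentially self-adjoint (Section \ref{s:inf}). We define the order parameter and the delocalized phase by
\[
\theta(z):=\frac1M\sum_{j(a)=0}\E\big(\Im\bG_{aa}(z)\big)^{1/2},\qquad
\cD:=\{E\in\R:\theta(E+\ii0)>0\}.
\]
A \emph{mobility edge} is a boundary point of $\cD$.

\begin{thm}[Continuity of the transition]\label{thm:cont}
Suppose that Assumption \ref{assu:A} holds.
\begin{itemize}
\item[(i)] For every $E\in\R$, the limit $\bG_{aa}(E+\ii0)$ exists almost surely. With constants as in Theorem \ref{thm:local}, for all $z,z'$ in the closed upper half-plane,
\[
|\theta(z)-\theta(z')|\le\frac1M\sum_{j(a)=0}\E|\bG_{aa}(z)-\bG_{aa}(z')|^{1/2}\le C|z-z'|^c .
\]
Moreover, $\theta(E+\ii0)$ is jointly continuous in $(E,\lambda)$.
\item[(ii)] The set $\cD$ is open, and $\theta(z)\le C|z-E_*|^c$ for every real $E_*\notin\cD$, in particular for every mobility edge.
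\item[(iii)] Almost surely, the spectral measure of every site is purely absolutely continuous in $\cD$, has a positive density almost everywhere in $\cD$, and has no absolutely continuous part in $\R\setminus\cD$.
\end{itemize}
\end{thm}

\begin{rem}
Part (i) is a criterion that involves a single scale. If $\theta(E+\ii\eta)>2C\eta^c$ for one $\eta>0$, then the spectrum is purely absolutely continuous in $(E-\eta,E+\eta)$.
\end{rem}

Let $E_1,\dots,E_N$ be the eigenvalues of $H$, with orthonormal eigenvectors $\psi_1,\dots,\psi_N$.

\begin{thm}[Dichotomy for the eigenvectors]\label{thm:vec}
Suppose that Assumption \ref{assu:A} holds. Fix $M$ and let $L\to\infty$.
\begin{itemize}
\item[(i)] For every compact interval $J\subset\cD$,
\[
\lim_{D\to\infty}\limsup_{L\to\infty}\frac1N\,\E\sum_{i:E_i\in J}\sum_a|\psi_i(a)|^2\,\mathbf 1\big(N|\psi_i(a)|^2>D\big)=0 .
\]
\item[(ii)] For every $E\notin\cD$ there is a random set $S\subset\X$ such that
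\[
\E|S|=O(N^{1-c}),\qquad \E\sum_{i:|E_i-E|\le N^{-1/2}}\ \sum_{a\notin S}|\psi_i(a)|^2=O(N^{1/2-c}).
\]
\end{itemize}
The expected numbers of eigenvalues in these two windows are of order $N$ and $N^{1/2}$, respectively.
\end{thm}

Thus eigenvectors occupy a positive fraction of the sample on intervals arbitrarily close to a mobility edge, and a polynomially small fraction at the edge itself. The next result shows that there are edges to which this applies.

\begin{thm}[Existence of mobility edges]\label{thm:edge}
Let $A$ be the Gaussian block band matrix of Example \ref{exa}. For every $M$ the set $\cD$ is bounded. For $M\ge M_0(d,s,\varepsilon,\lambda)$ it is nonempty, so there are at least two mobility edges.
\end{thm}

\subsection{Outline of the proof strategy and novelties}
Set $m_a(z):=(G_{aa}(z)+\ii)^{-1}$, so that $|m_a|\le1$ and $\eta|\partial_zm_a|\le1$. The results above are derived from the following estimate, which takes up most of the paper.

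\begin{thm}\label{thm:key}
With constants as in Theorem \ref{thm:local}, for every $z=E+\ii\eta$ with $\eta>0$,
\begin{equation}\label{key}
\frac1N\sum_a\E\big|\eta\,\partial_zm_a(z)\big|^2\le C\big(\eta^c+(N\eta)^{-c}\big).
\end{equation}
\end{thm}

Since $\partial_zG_{aa}=\sum_bG_{ab}G_{ba}$ and $\Im G_{aa}=\eta\sum_b|G_{ab}|^2$, this says that either $\Im G_{aa}$ is small or the phases of the terms $G_{ab}G_{ba}$ cancel. There are two steps.

\smallskip\noindent$\bullet$ (A tree at each scale) The graph of $H$ is not locally a tree, and no exact recursion is available. Given $\eta$, we single out the bonds of length about $R=\eta^{-2/s}$ and keep a subfamily of density $p$, with
\[
R^{-d}\ll\eta\ll p\ll R^{d-s}.
\]
Such a choice is possible exactly when $s<2d$. We take many copies of the system and rewire these bonds between the copies. An interpolation in the spirit of \cite{FL,BGT} shows that this hardly changes the law of $G_{aa}$. All the other disorder is kept \emph{identical} in the copies. Hence we never need the local density of states to be self-averaging with respect to that disorder, which may fail near a mobility edge. In the limit we obtain a cavity equation on a tree whose vertices are entire copies of the system.

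\smallskip\noindent$\bullet$ (Rigidity of the cavity equation) We show that every solution of this equation varies slowly with $z$ when $\eta\ll p$, uniformly in the system at the vertices. The two ends of a bond play symmetric roles. This forces a triangle inequality for the derivative of the self-energy to be almost an equality. On the other hand, each bond carries a phase which remains random when the Green's function is given, and a conducting cluster must branch. The two facts are compatible only if the derivative is small.

\smallskip
Near equality in a convexity inequality was used on trees at weak disorder in \cite{ASW}, and the hyperbolic geometry of the recursion in \cite{FHS}. The language of leads and transmission probabilities is standard in mesoscopic physics and is central in \cite{OA2}. We use no result of \cite{OA3,OA2}.

\subsection{Notation and organization}
Constants $c,C>0$ may change from line to line. Unless stated otherwise, they depend only on $d,s,\varepsilon,\lambda$, and exponents depend only on $d,s$. A dot denotes $\partial_z$. The \emph{self-energy} at $a$ is
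\[
\zeta_a:=\lambda V_a-1/G_{aa}.
\]
By Schur's formula it does not depend on $V_a$, and $\Im\zeta_a\ge\eta$, $\eta|\dot\zeta_a|\le\Im\zeta_a$.

We also use resolvents of matrices $H-\Sigma$, with $H$ Hermitian and $\Sigma$ diagonal, $\Im\Sigma\ge0$. They satisfy Ward's identity
\begin{equation}\label{ward}
\Im G_{aa}=\sum_b(\eta+\Im\Sigma_b)|G_{ab}|^2=\sum_b(\eta+\Im\Sigma_b)|G_{ba}|^2 .
\end{equation}
If two such resolvents differ by a matrix of rank $r$, then
\begin{equation}\label{rank}
\sum_a|G_{aa}-G'_{aa}|\le 2r/\eta .
\end{equation}

\begin{lem}[Spectral averaging]\label{lem:avg}
Let $P$ be a coordinate projection with $P_{aa}=1$, let $\xi$ be a standard Gaussian, and let $G=(H-\Sigma+\lambda\xi P-z)^{-1}$ with $H,\Sigma$ fixed as above. Then $\E\Im G_{aa}+\E|G_{aa}|^{3/4}\le C$.
\end{lem}
\begin{proof}
The function $h(\xi)=G_{aa}$ is bounded and analytic for $\Im\xi\le0$, with $\Im h>0$. By \eqref{ward}, $|h(-\ii)|\le1/\lambda$. Apply Poisson's formula at $-\ii$ to the harmonic functions $\Im h$ and $\Re(-\ii h)^{3/4}\ge\cos(3\pi/8)|h|^{3/4}$. The Gaussian density is at most a constant times the Cauchy density.
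\end{proof}

We also recall the two-site bound of \cite{AM}. For $0<\tau<1$, the average of $|G_{ab}|^\tau$ over $V_a$ and $V_b$ is at most $C_\tau$, uniformly in the other entries.

For a Poisson process $\Pi$ with finite intensity $\mu$ we use three standard facts \cite[Chapters 4, 18, 19]{LP}. The first is Mecke's formula, $\E\sum_{e\in\Pi}\varphi(e,\Pi)=\int\E\varphi(e,\Pi+\delta_e)\,\dd\mu(e)$, and its iterates. The other two state that, for bounded $F$ and $\nabla_eF:=F(\Pi+\delta_e)-F(\Pi)$,
\begin{equation}\label{poisson}
\operatorname{Var}F\le\int\E(\nabla_eF)^2\,\dd\mu(e),\qquad
\frac{\dd}{\dd u}\E_uF=\int\E_u\nabla_eF\,\dd(\mu_1-\mu_0)(e),
\end{equation}
where $\E_u$ refers to the intensity $(1-u)\mu_0+u\mu_1$.

Section \ref{s:main} derives the main results from Theorem \ref{thm:key}. Section \ref{s:lift} compares $H$ with a random lift, Section \ref{s:cav} derives the cavity equation, and Section \ref{s:phase} proves its rigidity. Theorem \ref{thm:key} is proved in Section \ref{s:key}. Section \ref{s:com} contains further comments.

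\section{Proofs of Theorems \ref{thm:local}, \ref{thm:cont}, \ref{thm:vec} and \ref{thm:edge}}\label{s:main}

\subsection{Proof of Theorem \ref{thm:local}}
Let $\delta=|z-z'|$. Join $z$ to $z'$ by the three segments through $z+\ii\delta$ and $z'+\ii\delta$. By \eqref{key}, at height $y$ we have $N^{-1}\sum_a\E|\dot m_a|\le Cy^{-1}(y^c+(Ny)^{-c})$, where we may take $c<1$. Integration along the path gives
\[
\frac1N\sum_a\E|m_a(z)-m_a(z')|\le C\big(\delta^c+(N\eta)^{-c}\big).
\]
If $|G_{aa}(z)|,|G_{aa}(z')|\le t$ with $t\ge1$, then $|G_{aa}(z)-G_{aa}(z')|\le4t^2|m_a(z)-m_a(z')|$. By Lemma \ref{lem:avg}, the complementary event contributes at most $Ct^{-1/4}$ to the left side of \eqref{local}. Optimizing over $t$ proves the theorem.\qed

\subsection{Proof of Theorem \ref{thm:cont}}\label{s:inf}
Every row of $\bH$ has finitely many nonzero entries. Let $\partial\X$ be the set of $a\in\X$ with $\bH_{ab}\ne0$ for some $b\notin\X$. Treating separately the blocks within distance $\sqrt L$ of the boundary, we get $\E|\partial\X|\le C_ANL^{-c}$, where $C_A$ depends also on the range of $A$.

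Let $z\notin\R$. If $(\bH-z)\psi=0$ pointwise, then $\psi|_\X$ is the image under $G$ of a vector supported on $\partial\X$. So the projection $P$ onto $\ker(\bH^*-z)$ satisfies $\sum_{a\in\X}P_{aa}\le|\partial\X|$. Stationarity gives $P=0$, which is essential self-adjointness. For the same reason, the restriction of $\bG$ to $\X$ differs from $G$ by a matrix of rank at most $|\partial\X|$. Hence
\begin{equation}\label{bdry}
\frac1N\sum_{a\in\X}\E|G_{aa}(z)-\bG_{aa}(z)|\le C_AL^{-c}/\eta .
\end{equation}
Letting $L\to\infty$, and using Cauchy's formula for the derivative, we obtain \eqref{local} and \eqref{key} for $\bG$, without the term $(N\eta)^{-c}$.

In particular $\int_0^1\E|\partial_z(\bG_{aa}+\ii)^{-1}|\,\dd\eta<\infty$ for each $E$. So $\bG_{aa}(E+\ii\eta)$ converges almost surely on the Riemann sphere, and the limit is finite by Lemma \ref{lem:avg}. Fatou's lemma extends the H\"older bound to the real axis. For fixed $\eta>0$, $\theta(E+\ii\eta)$ is continuous in $(E,\lambda)$ by strong resolvent convergence, and the limit $\eta\downarrow0$ is locally uniform. This proves (i), and (ii) follows.

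For (iii) we use rank-one arguments of \cite{JL,SW}. Outside $\cD$ the claim follows from Fubini's theorem. Suppose that $\bH_{ab}\neq0$, $a\ne b$. Then $\bG_{ab}$ is a linear combination of Herglotz functions, and it is not identically zero since $z^2\bG_{ab}(z)\to-\bH_{ab}$ as $z\to\ii\infty$. Its boundary values are therefore finite and nonzero almost everywhere.

Fix $E$ outside a null set, and write $Y=\Im\bG(E+\ii0)$, a positive semidefinite kernel. Suppose that for some value of $V_b$ we have $\bG_{ab}(E+\ii0)\ne0$, $Y_{bb}>0$ and $Y_{aa}=0$. Then $Y_{ab}=0$. After adding a real $\delta\ne0$ to $\lambda V_b$, the rank-one formula gives
\[
Y'_{aa}=\Big|\frac{\delta\,\bG_{ab}}{1+\delta\,\bG_{bb}}\Big|^2Y_{bb}>0 .
\]
So at most one value of $V_b$ has this property. By connectivity, almost surely the numbers $Y_{aa}$ are either all positive or all zero. By ergodicity, they are almost surely all positive for almost every $E\in\cD$.

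Let $\mathcal N_a$ be the set of $E\in\cD$ at which $\zeta_a(E+\ii\eta)$ does not converge to a point of the open upper half-plane. We have shown that it is almost surely a Lebesgue null set. It does not depend on $V_a$, and it carries the singular part of the spectral measure $\mu_a$ in $\cD$. By Lemma \ref{lem:avg}, the average of $\mu_a$ over $V_a$ has a bounded density. Hence $\mu_a(\mathcal N_a)=0$ almost surely.\qed

\subsection{Proof of Theorem \ref{thm:vec}}
In this proof constants may depend on $M$, on the law of $A$ and on the energy range. Schur's formula and the two-site bound show that $\zeta_a$ is tight, uniformly in $a$, $L$ and $0<\eta\le1$. Averaging $\Im(\lambda V_a-\zeta_a)^{-1}$ over $V_a$ gives $c\le\E\Im G_{aa}\le C$. This proves the claim on the numbers of eigenvalues.

Apply \eqref{local}, \eqref{bdry} and Theorem \ref{thm:cont}(i) at the intermediate height $\max(\eta,L^{-c'})$, with $c'>0$ small. We get
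\begin{equation}\label{fin}
\frac1N\sum_a\E|G_{aa}(E+\ii\eta)-\bG_{aa}(E+\ii0)|^{1/2}\le C\big(\eta^c+(N\eta)^{-c}+L^{-c}\big).
\end{equation}
Write $\rho_a(E)=\Im G_{aa}(E+\ii\eta)=\sum_i\eta|\psi_i(a)|^2/((E_i-E)^2+\eta^2)$.

For (ii), take $\eta=N^{-1/2}$. By \eqref{fin}, $N^{-1}\sum_a\E\rho_a(E)^{1/2}\le\delta:=CN^{-c}$. The set $S=\{a:\rho_a(E)>\delta\}$ has $\E|S|\le N\delta^{1/2}$, and the sum in (ii) is at most $2\eta\sum_{a\notin S}\rho_a(E)\le2N^{1/2}\delta$.

For (i), take $\eta=D/N$ with $D\ge1$, and a compact interval $J'\subset\cD$ containing $J$ in its interior. If $N|\psi_i(a)|^2>D^4$, then $\rho_a\ge D/2$ on the interval $|E-E_i|\le D\eta$, and the Poisson kernel has mass at least $\pi/2$ on that interval. Let $\chi_t(\rho)=\min(\rho,(2t-\rho)_+)$. For $D\ge4t$ and large $L$ we obtain
\[
\sum_{i:E_i\in J}|\psi_i(a)|^2\mathbf 1\big(N|\psi_i(a)|^2>D^4\big)\le\int_{J'}\big(\rho_a-\chi_t(\rho_a)\big)\,\dd E .
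\]
Average over $a$ and take the expectation. By \eqref{bdry}, the expected eigenvalue distribution converges weakly to the density of states $\varpi$, which has no atoms. By \eqref{fin}, the upper limit of the right side is thus at most
\[
\pi\varpi(J')-\frac1M\sum_{j(a)=0}\int_{J'}\E\chi_t\big(\Im\bG_{aa}(E+\ii0)\big)\,\dd E+Ct^{1/2}D^{-c}.
\]
Let $D\to\infty$ and then $t\to\infty$. The limit is zero by Theorem \ref{thm:cont}(iii).\qed

\subsection{Proof of Theorem \ref{thm:edge}}
\emph{Boundedness.} This is a version of the fractional moment argument of \cite{AM}. Constants may depend on $M$. Let $\tau=1/20$ and $\eta\le1$. Let $\mathsf X<\infty$ be the supremum of $\E(\Im G_{aa})^\tau$ over all deterministic finite restrictions of $\bH$ and all their sites $a$. Fix one of them. Let $h$ be the off-diagonal part of row $a$, and let $G'$ be the resolvent with $a$ removed. Then $h$ and $G'$ are independent, and $\zeta_a=z-A_{aa}+hG'h^*$. We have
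\begin{gather*}
(\Im\zeta_a)^\tau\le\eta^\tau+\sum_b|h_b|^{2\tau}(\Im G'_{bb})^\tau,\\
\E_{V_a}|G_{aa}|^{2\tau}\le\frac{C}{(1+|\zeta_a|)^{2\tau}}\le\frac{C}{|E|^{2\tau}}\Big(1+|A_{aa}|^{2\tau}+\sum_{x,y}|h_xh_yG'_{xy}|^{2\tau}\Big).
\end{gather*}
As a function of $(V_x,V_y)$, the quantity $(\Im G'_{bb})^{1/2}$ has the form $\|P_1\|/|P_2|$, with a vector polynomial $P_1$ and a scalar polynomial $P_2$ of degree at most two. For such polynomials of Gaussians, the $L^q$ means of any two nonzero orders $q>-1/2$ are comparable \cite{CW}. Since $8\tau<1/2$, the Cauchy--Schwarz inequality gives $(\E_{V_x,V_y}(\Im G'_{bb})^{2\tau})^{1/2}\le C\E_{V_x,V_y}(\Im G'_{bb})^\tau$. Together with the two-site bound this yields $\E|G'_{xy}|^{2\tau}(\Im G'_{bb})^\tau\le C\mathsf X$.

All moments of $\sum_b|h_b|^{2\tau}$ are bounded, and $\Im G_{aa}=|G_{aa}|^2\Im\zeta_a$. Hence $\mathsf X\le C|E|^{-2\tau}(\eta^\tau+\mathsf X)$. For large $|E|$ this gives $\mathsf X\le\eta^\tau$, so $E\notin\cD$.

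\smallskip
\emph{Nonemptiness.} Now constants are independent of $M$. Since $\E\sum_b|\bH_{ab}|^2\le C$, the measure $\varpi$ gives mass at least $1/2$ to a fixed interval. So for each $\eta\le1$ there is $E$ with $\E\Im\bG_{aa}(E+\ii\eta)\ge c_1$, where $c_1>0$ is independent of $\eta$ and $M$.

Let $n_j=M^{-1}\sum_{j(b)=j}\Im G_{bb}$. Resampling the upper triangular part of one row has rank at most two. By \eqref{rank} and the Efron--Stein inequality, $\sum_j\operatorname{Var}n_j\le CN/(M\eta)^2$. By \eqref{bdry}, the corresponding variable in infinite volume has variance at most $C/(M\eta^2)$.

Write $h=h^A+h^B$ according to \eqref{model}. We have $\Im\zeta_a\ge h(\Im\bG')h^*$. Given $\bG'$ and $h^B$, this Gaussian quadratic form has mean at least $n_{j(a)}/2-C/(M\eta)$, by \eqref{rank} and $1-2d\beta>1/2$. Its variance is at most $C(1+\|h^B\|^2)/(M\eta^2)$, and $\E\|h^B\|^2\le C$. Therefore $\mathbb P(\Im\zeta_a<c_1/4)\to0$ as $M\to\infty$ with $\eta$ fixed.

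By Lemma \ref{lem:avg}, this event contributes $o(1)$ to $\E\Im\bG_{aa}$. On its complement $\Im\bG_{aa}\le4/c_1$. Hence $\theta(E+\ii\eta)\ge c_1^{3/2}/4$ for large $M$. The constants in Theorem \ref{thm:cont}(i) do not depend on $M$. Choosing first $\eta$ small and then $M$ large gives $E\in\cD$.\qed

\section{Comparison with a random lift}\label{s:lift}

From now on we condition on $A$. In Sections \ref{s:lift}--\ref{s:phase} we fix $z=E+\ii\eta$, a partition of $\X$ into \emph{cells} $Q$, and numbers $n,p$ such that
\begin{equation}\label{cells}
|Q|\ge n,\qquad \frac p{|Q|}\le p_{ab}\quad(a\ne b\in Q),\qquad \eta\le p\le1,\qquad \omega:=\frac{p}{n\eta^2}\le1 .
\end{equation}
Note that $(n\eta)^{-1}\le\omega$.

\subsection{Construction of the lift}
Define $p^0_{ab}\in[0,p_{ab}]$ by $1-p_{ab}=(1-p^0_{ab})e^{-p/|Q|}$ if $a,b$ lie in the same cell $Q$, and by $p^0_{ab}=p_{ab}$ otherwise. The \emph{base} $(V^0,B^0)$ is distributed as $(V,B)$, with $p^0_{ab}$ in place of $p_{ab}$.

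For $K\ge1$, start from $K$ identical copies of $(A,V^0,B^0)$, indexed by $\X\times\{1,\dots,K\}$. For $u\in[0,1]$ take an independent Poisson process of \emph{bonds}. A bond is an ordered pair $x=(a,i)$, $y=(b,i')$ with $a,b$ in a common cell $Q$. Its intensity is
\[
\frac{p}{2|Q|}\Big((1-u)\delta_{ii'}+\frac uK\Big).
\]
Each bond carries a uniform time stamp and independent standard Gaussians $v,v',g$. In the order of the time stamps, each bond with $x\ne y$ overwrites four entries:
\begin{equation}\label{over}
V_x\leftarrow v,\qquad V_y\leftarrow v',\qquad B_{xy}=B_{yx}\leftarrow g .
\end{equation}
The resulting matrix $A\otimes I+\lambda V+B$ is the \emph{lift}. We write $G$ for its resolvent and $\E_u$ for the expectation, including the base.

For $u=0$, each copy has the law of \eqref{model}. For every $u$, the entry $V_x$ is a standard Gaussian, supplied either by the base or by a bond. So Lemma \ref{lem:avg} gives
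\begin{equation}\label{apriori}
\E_u\Im G_{xx}+\E_u|G_{xx}|^{3/4}\le C .
\end{equation}

Let $f(w)=|w+\ii|^{-2}$ for $|w+\ii|\ge1$, extended smoothly to $\mathbb C$. Its first two derivatives are bounded, and
\begin{equation}\label{fdecay}
|f(w+w')-f(w)|\le C|w'|/|w+\ii|\qquad(\Im w\ge0).
\end{equation}
Put $F=\sum_xf(G_{xx})=\sum_x|m_x|^2$.

\begin{pro}\label{pro:lift}
Uniformly in $K$, we have $|\E_1F-\E_0F|\le CNK(p/\eta)\,\omega^c$.
\end{pro}

Let $x$ be a uniform vertex of the lift. Let $y_0$ be uniform in the same cell and the same copy as $x$. Let $y_1$ be uniform in the same cell and a uniformly chosen copy. Then \eqref{poisson} reads
\begin{equation}\label{russo}
\frac{\dd}{\dd u}\E_uF=\frac{pNK}2\,\E_u\big(\nabla_{xy_1}F-\nabla_{xy_0}F\big).
\end{equation}
Here we may assume that the new bond is applied last, since the law of the lift depends only on the positions of the bonds. Each of the pairs $(x,y_0)$ and $(x,y_1)$ is exchangeable, and given one point the other is uniform on at least $n$ vertices.

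\subsection{The effect of one bond}
For $\Im\sigma\ge0$, let $F_x(v,\sigma)$ be the change of $F$ when $\lambda V_x$ is replaced by $\lambda v-\sigma$. Set $h_x(\sigma)=\eta\,\E_vF_x(v,\sigma)$. Then
\begin{equation}\label{hlip}
|h_x(\sigma)|\le C,\qquad|h_x(\sigma)-h_x(\sigma')|\le C|\sigma-\sigma'| .
\end{equation}
The first bound is \eqref{rank}. For the second, the resolvent identity and \eqref{ward} bound the trace norm of the difference of the two resolvents by $\eta^{-1}|\sigma-\sigma'|(\Im G^\sigma_{xx}\Im G^{\sigma'}_{xx})^{1/2}$, and we apply Lemma \ref{lem:avg}.

For a new bond $(x,y)$ with marks $v,v',g$, write $\Gamma_x=(\lambda v-\zeta_x)^{-1}$ and $\Gamma_y=(\lambda v'-\zeta_y)^{-1}$.

\begin{lem}\label{lem:one}
For $y=y_0$ and for $y=y_1$, we have $\big|\eta\,\E_u\nabla_{xy}F-2\E_uh_x(g^2\Gamma_y)\big|\le C(n\eta)^{-c}$.
\end{lem}

\begin{proof}
By exchangeability it suffices to show that $\eta\,\E_u|\mathcal R|\le C(n\eta)^{-c}$, where
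\[
\mathcal R:=\nabla_{xy}F-F_x(v,g^2\Gamma_y)-F_y(v',g^2\Gamma_x).
\]
By \eqref{rank}, $\eta|\mathcal R|\le C$. So we may assume that $\ell:=n\eta$ is large. Set $t=\ell^{1/100}$, $\delta=\ell^{-1/4}$, $\tau=\ell^{1/3}$ and $\chi_{ab}=|G_{ab}|+|G_{ba}|$. Let $\mathcal G$ be the event that $x\ne y$, $B_{xy}=0$, $\chi_{xy}\le\delta$, and
\[
V_x,\ V_y,\ v,\ v',\ g,\ G_{xx},\ G_{yy},\ \Gamma_x,\ \Gamma_y,\ (\lambda v-\zeta_x-g^2\Gamma_y)^{-1},\ (\lambda v'-\zeta_y-g^2\Gamma_x)^{-1}
\]
are all at most $t$ in modulus. The expected number of nonzero entries in a row of $B$ is bounded, and $\sum_y\chi_{xy}^2\le4\Im G_{xx}/\eta$. Together with \eqref{apriori} and Lemma \ref{lem:avg}, this gives $\mathbb P(\mathcal G^c)\le C(n^{-1}+t^{-3/4}+t\ell^{-1/2})$.

We now work on $\mathcal G$. The bond adds to the $\{x,y\}$ block the matrix
\[
W=\begin{pmatrix}\lambda(v-V_x)&g\\ g&\lambda(v'-V_y)\end{pmatrix}.
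\]
Let $\mathsf G$ be the $\{x,y\}$ block of $G$ and let $\mathsf G_0$ be its diagonal part. Put $T=W(1+\mathsf GW)^{-1}$ and $T^0=W(1+\mathsf G_0W)^{-1}$. The entries of $(\mathsf G_0^{-1}+W)^{-1}$ are at most $t^3$ by the definition of $\mathcal G$. From
\[
T^0=W-W(\mathsf G_0^{-1}+W)^{-1}W,\qquad T-T^0=-T(\mathsf G-\mathsf G_0)T^0
\]
we get $\|T^0\|+\|T\|\le Ct^5$ and $\|T-T^0\|\le C\delta t^{10}$.

At any vertex $a$ of the lift, the new diagonal entry of the resolvent is $G_{aa}+X_a+Y_a+Z_a+R_a$, where
\[
X_a=-T^0_{xx}G_{ax}G_{xa},\quad Y_a=-T^0_{yy}G_{ay}G_{ya},\quad Z_a=-T_{xy}G_{ax}G_{ya}-T_{yx}G_{ay}G_{xa},
\]
and $|R_a|\le C\delta t^{10}(\chi_{ax}^2+\chi_{ay}^2)$. A direct computation gives $T^0_{xx}=w/(1+wG_{xx})$ with $w=\lambda(v-V_x)-g^2\Gamma_y$. Hence $F_x(v,g^2\Gamma_y)=\sum_a(f(G_{aa}+X_a)-f(G_{aa}))$, and likewise for $y$.

Since $\sum_a(\chi_{ax}^2+\chi_{ay}^2)\le8t/\eta$, dropping $R_a$ changes $\eta\mathcal R$ by at most $C\delta t^{11}$. By \eqref{fdecay}, the vertices with $|G_{aa}+\ii|>\tau$ contribute at most $Ct^6/\tau$ to $\eta\mathcal R$. For the other vertices we use that the differential $Df$ is $\frac12$-H\"older:
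\begin{align*}
&\big|f(G_{aa}+X_a+Y_a+Z_a)-f(G_{aa}+X_a)-f(G_{aa}+Y_a)+f(G_{aa})-Df(G_{aa})Z_a\big|\\
&\qquad\le C|X_a||Y_a|^{1/2}+C|Z_a|\big(|X_a|+|Y_a|+|Z_a|\big)^{1/2}\le Ct^8\big(\chi_{ax}^2\chi_{ay}+\chi_{ax}\chi_{ay}^2\big).
\end{align*}
For such $a$, the average of $\chi_{ay}$ over $y$, given $x$, is at most $2(\tau/\ell)^{1/2}$ by \eqref{ward}. The same holds with $x$ and $y$ exchanged. So these errors contribute at most $Ct^9(\tau/\ell)^{1/2}$ to $\eta\,\E_u|\mathcal R|$.

It remains to bound the linear terms, for which we must use cancellations. Their sum over these vertices equals $-2\Re\big(T_{xy}(G\Phi G)_{yx}+T_{yx}(G\Phi G)_{xy}\big)$, where $\Phi$ is a diagonal matrix of bounded norm that does not depend on $x,y$. When $|G_{xx}|\le t$,
\[
\sum_y\big(|(G\Phi G)_{yx}|^2+|(G\Phi G)_{xy}|^2\big)\le Ct/\eta^3 .
\]
After averaging over $y$, the linear terms contribute at most $Ct^6\ell^{-1/2}$. Every error is bounded by a negative power of $\ell$.
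\end{proof}

\subsection{Concentration over the copies}

\begin{lem}\label{lem:conc}
We have $\big|\E_uh_x(g^2\Gamma_{y_0})-\E_uh_x(g^2\Gamma_{y_1})\big|\le C\omega^c$.
\end{lem}

\begin{proof}
Given the lift and $x$, let $\mu_0$ and $\mu_1$ be the laws of $(G_{yy},V_y)\in\R^3$ for $y=y_0$ and $y=y_1$. Let $\varphi:\R^3\to[0,1]$ have Lipschitz constant at most $\kappa\ge1$, and put $Y_{Q,i}=\sum_{y\in Q\times\{i\}}\varphi(G_{yy},V_y)$. Adding a bond changes the lift by rank at most two, and changes $V$ at no more than two vertices. Hence $\sum_{Q,i}|\nabla_eY_{Q,i}|\le C\kappa/\eta$. The total intensity of the bonds is $pNK/2$, so \eqref{poisson} gives
\begin{equation}\label{var}
\sum_{Q,i}\operatorname{Var}(Y_{Q,i}\mid\text{base})\le C\kappa^2pNK/\eta^2 .
\end{equation}
By symmetry, the conditional mean of $Y_{Q,i}$ does not depend on $i$. There are at most $NK/n$ pairs $(Q,i)$. The Cauchy--Schwarz inequality now yields $\E_u|\mu_0(\varphi)-\mu_1(\varphi)|\le C\kappa\,\omega^{1/2}$.

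Let $\mathsf d$ be the Kantorovich distance for the metric $\min(1,|\cdot|)$ on $\R^3$. For $r\ge1$, take a partition of unity on $[-r,r]^3$ with mesh $1/r$. It consists of $O(r^6)$ functions with Lipschitz constants $O(r)$. By Kantorovich duality and \eqref{apriori},
\[
\E_u\mathsf d(\mu_0,\mu_1)\le C\big(r^{-3/4}+r^7\omega^{1/2}\big).
\]
Optimizing over $r$, we can couple $y=y_0$ and $y'=y_1$, independently of $v'$ and $g$, so that
\[
\E_u\min\big(1,|G_{yy}-G_{y'y'}|+|V_y-V_{y'}|\big)\le C\omega^c .
\]
Now
\[
\Gamma_y-\Gamma_{y'}=\lambda\Gamma_y\Gamma_{y'}(V_y-V_{y'})+\big(1-\lambda(v'-V_y)\Gamma_y\big)\big(1-\lambda(v'-V_{y'})\Gamma_{y'}\big)(G_{yy}-G_{y'y'}),
\]
and $g,v',V_y,V_{y'},\Gamma_y,\Gamma_{y'}$ have bounded moments of order $3/4$. Truncating them at a small power of $1/\omega$, we obtain $\E_u\min(1,g^2|\Gamma_y-\Gamma_{y'}|)\le C\omega^c$. We conclude by \eqref{hlip}.
\end{proof}

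Proposition \ref{pro:lift} follows from \eqref{russo} and Lemmas \ref{lem:one} and \ref{lem:conc}.

\section{The cavity equation}\label{s:cav}

In this section and the next one the base is fixed, and $u=1$.

\subsection{The cavity model}
For each cell $Q$, let $\nu_Q$ be a law on pairs $(\zeta,\dot\zeta)\in\mathbb C^2$ with $\Im\zeta\ge\eta$ and $\eta|\dot\zeta|\le\Im\zeta$. Independently for each $a\in\X$, take a standard Gaussian $v_a$ and a Poisson number of \emph{leads}, with mean $p$. A lead $e$ at the vertex $a_e\in Q$ carries independent marks: standard Gaussians $g_e,v'_e$, and a pair $(\zeta_e,\dot\zeta_e)$ with law $\nu_Q$. A vertex without leads is \emph{vacant}. Put $V_a=V^0_a$ if $a$ is vacant and $V_a=v_a$ otherwise. Set
\[
\sigma_e=\frac{g_e^2}{\lambda v'_e-\zeta_e},\qquad\dot\sigma_e=\frac{g_e^2\,\dot\zeta_e}{(\lambda v'_e-\zeta_e)^2},\qquad
\Sigma_a=\sum_{e:a_e=a}\sigma_e,\qquad\dot\Sigma_a=\sum_{e:a_e=a}\dot\sigma_e,
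\]
and define
\begin{equation}\label{cavity}
G=(A+B^0+\lambda V-\Sigma-z)^{-1},\quad\dot G=G(1+\dot\Sigma)G,\quad\zeta_a=\lambda V_a-\frac1{G_{aa}},\quad\dot\zeta_a=\frac{\dot G_{aa}}{G_{aa}^2}.
\end{equation}
We also put $\dot m_a=-\dot G_{aa}/(G_{aa}+\ii)^2$. The family $(\nu_Q)$ is \emph{self-consistent} if $(\zeta_a,\dot\zeta_a)$ has law $\nu_Q$ when $a$ is uniform in $Q$, for every $Q$.

\begin{lem}\label{lem:limit}
Every sequence $K\to\infty$ has a subsequence along which $(V_x,G_{xx},\dot G_{xx})$, for a uniform vertex $x$ of the lift, converges in law to $(V_a,G_{aa},\dot G_{aa})$, for a uniform vertex $a$ of a self-consistent cavity model.
\end{lem}

\begin{proof}
Here $N$ and $\eta$ are fixed. Let $y$ be uniform in $Q\times\{1,\dots,K\}$. The variables $V_y$, $G_{yy}$, $\dot G_{yy}$ are tight, and so is $1/G_{yy}$ by Schur's formula. Pass to a subsequence along which they converge jointly in law for every $Q$. Let $\nu_Q$ be the limiting law of $(\zeta_y,\dot\zeta_y)$.

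A perturbation of rank $r$ changes $\dot G=G^2$ by at most $4r/\eta^2$ in trace norm. As in \eqref{var}, averages of bounded Lipschitz functions of these variables over $Q\times\{1,\dots,K\}$ therefore have variance $O(1/K)$. So the empirical laws converge in probability.

Remove the first copy and all bonds that touch it, and let $G'$ be the resulting resolvent. The rank of this modification is tight, so the empirical laws for $G'$ have the same limits. The removed bonds are independent of $G'$. Their numbers at the vertices of the first copy converge to independent Poisson variables with mean $p$. With probability tending to one, their other ends are distinct vertices of the other copies, and these are chosen uniformly in the corresponding cells.

Since $\|G'\|\le\eta^{-1}$ and $\|\dot G'\|\le\eta^{-2}$, the entries of $G'$ and $\dot G'$ between distinct ends tend to zero in probability. The pairs $(\zeta,\dot\zeta)$ at the ends are asymptotically independent, with laws $\nu_Q$. After the potentials at the ends are overwritten as in \eqref{over}, the block of $G'$ on the ends thus converges to $\operatorname{diag}((\lambda v'_e-\zeta_e)^{-1})$, together with its derivative. By Schur's formula, the block of $G$ on the first copy and its derivative converge in law to \eqref{cavity}. The copies are exchangeable, which gives self-consistency and the claim.
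\end{proof}

\subsection{Slow variation of the lift}
The next proposition is proved in Section \ref{s:phase}.

\begin{pro}\label{pro:cav}
For every self-consistent cavity model,
\[
\frac1N\sum_a\E\,\eta|\dot m_a|\le C\varrho\,(\eta/p+p)^c,\qquad
\varrho:=1+\frac1N\sum_a\Big((V^0_a)^2+\E|G_{aa}|^{3/4}+\E\Im G_{aa}\Big).
\]
\end{pro}

Let $\mathfrak d_K\le1$ and $\varrho_K$ be the analogues of the left side and of $\varrho$ for the lift, conditionally on the base. Lemma \ref{lem:limit} and Proposition \ref{pro:cav} give $\limsup_K(\mathfrak d_K-C\varrho_K(\eta/p+p)^c)\le0$ for every base. By \eqref{apriori}, the expectation of $\varrho_K$ over the base is bounded. Fatou's lemma yields
\begin{equation}\label{liftder}
\limsup_{K\to\infty}\frac1{NK}\sum_x\E_1\,\eta|\dot m_x|\le C(\eta/p+p)^c .
\end{equation}

\section{Phase cancellation: Proof of Proposition \ref{pro:cav}}\label{s:phase}

For a function $\varphi_e$ of a lead and of the configuration, write $\langle\varphi_e\rangle=(Np)^{-1}\E\sum_e\varphi_e$. This is a probability average. In this section $f$ and $f'$ denote leads.

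\subsection{Flux balance}
For a lead $e$ at $a$, put $\zeta^-_e=\zeta_a-\sigma_e$ and $\dot\zeta^-_e=\dot\zeta_a-\dot\sigma_e$. These are the values of $\zeta_a,\dot\zeta_a$ in the configuration without $e$, and they do not depend on $v_a$. By Mecke's formula and self-consistency, under $\langle\cdot\rangle$ the cell of $a$ is $Q$ with probability $|Q|/N$. Given the cell, the pairs $(\zeta_e,\dot\zeta_e)$ and $(\zeta_e^-,\dot\zeta_e^-)$ both have law $\nu_Q$, and they and the Gaussians $v_a,v'_e,g_e$ are all independent.

Define $\gamma_e=\eta|\dot\zeta_e|/\Im\zeta_e\in[0,1]$, and $\gamma^-_e$ in the same way. Note that $\eta|\dot\sigma_e|=\gamma_e\Im\sigma_e$. The transmission probability of $e$ is
\begin{equation}\label{T}
T_e:=4\Im\sigma_e\,\Im\zeta_e^-\,|G_{aa}|^2=\frac{4g_e^2\,\Im\zeta_e\,\Im\zeta^-_e}{|(\lambda v_a-\zeta_e^-)(\lambda v'_e-\zeta_e)-g_e^2|^2}\in[0,1].
\end{equation}
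The last expression is symmetric in the two ends of the bond. Therefore
\begin{equation}\label{sym}
\fa:=\langle T_e\gamma_e\rangle=\langle T_e\gamma^-_e\rangle .
\end{equation}

For distinct leads $e,f$ put
\[
P_{ef}=4\Im\sigma_e\Im\sigma_f|G_{a_ea_f}|^2,\qquad\alpha_{ef}=4\eta\,\Im\sigma_e\,G_{a_ea_f}G_{a_fa_e}\dot\sigma_f,
\]
and let $P_{ee}=\alpha_{ee}=0$. Since $\Im G_{aa}=|G_{aa}|^2(\Im\zeta^-_e+\Im\sigma_e)$, Ward's identity gives $\sum_fP_{ef}\le T_e$ and $\sum_fP_{fe}\le T_e$. Also $|\alpha_{ef}|=(P_{ef}P_{fe})^{1/2}\gamma_f$. Hence
\begin{equation}\label{rows}
\sum_f|\alpha_{ef}|\le1,\qquad\sum_e|\alpha_{ef}|\le T_f\gamma_f .
\end{equation}
By \eqref{cavity}, for $a=a_e$,
\[
G_{aa}^2\dot\zeta_e^-=\sum_bG_{ab}G_{ba}+\sum_{f\ne e}G_{aa_f}G_{a_fa}\dot\sigma_f .
\]
Multiplying by $4\eta\Im\sigma_e$ gives $T_e\gamma_e^-\le|\sum_f\alpha_{ef}|+4\eta\Im\sigma_e\sum_b|G_{ab}G_{ba}|$. By \eqref{ward}, the sum of the last term over $e$ is at most $4\eta\sum_b\Im G_{bb}$. Together with \eqref{sym} and \eqref{rows}, this shows that
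\begin{equation}\label{sandwich}
\fa-4\varrho\eta/p\ \le\ \Big\langle\Big|\sum_f\alpha_{ef}\Big|\Big\rangle\ \le\ \Big\langle\sum_f|\alpha_{ef}|\Big\rangle\ \le\ \fa .
\end{equation}
We take the difference of the squares of the two middle sums, and use $\sum_f|\alpha_{ef}|\le1$. The result is
\begin{equation}\label{align}
\Big\langle\sum_{f\ne f'}|\alpha_{ef}||\alpha_{ef'}|\big(1-\cos(\arg\alpha_{ef}-\arg\alpha_{ef'})\big)\Big\rangle\le8\varrho\eta/p .
\end{equation}

We shall prove that
\begin{equation}\label{abound}
\fa\le C\varrho\,(\eta/p+p)^c .
\end{equation}
We may assume that $\fa>0$. Set $t=(C_0\varrho/\fa)^{20}$, where $C_0$ is a large constant. In particular $t$ is large, $\varrho\le t$ and $\fa\ge2/t$. To prove \eqref{abound}, it suffices to derive a contradiction from
\begin{equation}\label{contra}
\eta/p+p\le t^{-C_*},
\end{equation}
where $C_*\ge10$ is a large absolute constant. All other exponents below are absolute and independent of $C_*$.

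\subsection{Random phases}
Call a lead $f$ \emph{regular} if it is the only lead at its vertex and, with $w_f:=\lambda v_{a_f}-\sigma_f$,
\[
|w_f|\le t^4,\qquad|\zeta_f|\le t^4,\qquad-\Im w_f\ge t^{-4},\qquad\Im\zeta_f\ge t^{-4}.
\]

\begin{lem}\label{lem:phase}
We have $\big\langle\sum_{f\text{ regular}}\sum_{f'\ne f}|\alpha_{ef}||\alpha_{ef'}|\big\rangle\le t^C\eta/p$.
\end{lem}

\begin{proof}
Single out $f$ by Mecke's formula, and suppose that it is alone at its vertex. Condition on the rest of the configuration and on $(w_f,\zeta_f,\dot\zeta_f)$. This determines $G$, the regularity of $f$, the modulus $|\alpha_{ef}|$, and $\alpha_{ef'}$ for every $f'\ne f$. Of the three real variables $v_{a_f},|g_f|,v'_f$, one degree of freedom remains. We take it to be $x=\lambda v'_f-\Re\zeta_f$.

Write $y=\Im\zeta_f$ and $h=-\Im w_f=\Im\sigma_f$. Then
\[
g_f^2=h(x^2+y^2)/y,\qquad\lambda v_{a_f}=\Re w_f+hx/y .
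\]
Changing variables from $(v_{a_f},|g_f|)$ to $(\Re w_f,h)$, we find that the conditional density of $x$ is proportional to
\[
(x^2+y^2)^{1/2}e^{-U(x)},\qquad U(x)=\frac{(x+\Re\zeta_f)^2}{2\lambda^2}+\frac{(\Re w_f+hx/y)^2}{2\lambda^2}+\frac{hx^2}{2y}.
\]
If $f$ is regular, the quadratic function $U$ satisfies $\lambda^{-2}\le U''\le t^C$, and its minimizer $x_0$ satisfies $|x_0|\le t^C$. Thus $\int(x^2+y^2)^{1/2}e^{U(x_0)-U(x)}\dd x\le t^C$. So the conditional density is at least $t^{-C}$ on an interval of length $t^{-C}$ around $x_0$.

Up to a conditionally fixed constant, $\arg\alpha_{ef}$ equals $\phi(x)=2\arg(x+\ii y)\in(0,2\pi)$. On the interval above, $|\phi'(x)|=2y/(x^2+y^2)$ lies between $t^{-C}$ and $t^C$. The conditional law of $\phi$ therefore dominates $t^{-C}$ times Lebesgue measure on an arc of length $t^{-C}$. Hence the conditional mean of $1-\cos(\phi-\phi_0)$ is at least $t^{-C}$, for every $\phi_0$. Insert this in \eqref{align}.
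\end{proof}

\subsection{Branching}
It remains to show that the sum over $f$ is not always dominated by a single term.

\begin{lem}\label{lem:branch}
Under \eqref{contra}, we have $\big\langle\sum_{f\text{ regular}}\sum_{f'\ne f}|\alpha_{ef}||\alpha_{ef'}|\big\rangle\ge t^{-C}$.
\end{lem}

\begin{proof}
Call a pair $(\zeta,\dot\zeta)$ \emph{active} if $|\zeta|\le t$, $\Im\zeta\ge1/t$ and $\eta|\dot\zeta|\ge\Im\zeta/t$. For $b\in Q$ let $q_b$ be the $\nu_Q$-probability of this event. In a given configuration, call $b$ \emph{good} if it is vacant, $|V^0_b|\le t$ and $|G_{bb}|\le t$.

A \emph{standard insertion} at a good vertex $b$ adds a lead $f$ whose pair is active and for which $v_b,v'_f,g_f\in[1,2]$. Such marks have probability $cq_b$. The lead $f$ is then regular, and
\begin{equation}\label{insert}
\Im\sigma_f\ge ct^{-3},\qquad\gamma_f\ge1/t,\qquad|\Delta_b|\le Ct,
\end{equation}
where $\Delta_b=\lambda(v_b-V^0_b)-\sigma_f$ is the change of the diagonal entry at $b$.

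\smallskip
\emph{Step 1: the coupling between good vertices.} Put
\[
Y_b=p\sum_{b'\text{ good}}q_{b'}\big(|G_{bb'}|^2+|G_{b'b}|^2\big).
\]
A standard insertion at $b'$ divides $G_{bb'}$ and $G_{b'b}$ by $1+\Delta_{b'}G_{b'b'}$, whose modulus is at most $Ct^2$. Mecke's formula and \eqref{ward} give
\[
ct^{-7}\,\E Y_b\le\E\sum_f\Im\sigma_f\big(|G_{ba_f}|^2+|G_{a_fb}|^2\big)\le2\E\Im G_{bb}.
\]
Call $b$ \emph{very good} if it is good and $Y_b\le t^8$. By Markov's inequality, a uniformly chosen vertex fails to be very good with probability at most $p+C\varrho t^{-3/4}$.

\smallskip
\emph{Step 2: one lead.} Let $r=t^{1/10}$. Call a lead $f$ at $b$ \emph{typical} if $b$ is very good in the configuration without $f$, if $T_f\gamma_f\ge1/r$, and if
\[
|v_b|,\quad|v'_f|,\quad|g_f|,\quad|\lambda v'_f-\zeta_f|^{-1},\quad|G_{bb}|
\]
are at most $r$ in the configuration with $f$. By Step 1 and Lemma \ref{lem:avg},
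\[
\big\langle T_f\gamma_f\mathbf 1(f\text{ not typical})\big\rangle\le p+C\varrho r^{-3/4}\le\fa/4,
\]
provided that $C_0$ is large. So \eqref{rows}, \eqref{sandwich} and \eqref{contra} give $\langle\sum_{f\text{ typical}}|\alpha_{ef}|\rangle\ge\fa/2$.

A typical lead has an active pair. Indeed, $T_f\le4\Im\sigma_f|G_{bb}|$ gives $\Im\sigma_f\ge1/(4r^2)$. Hence $|\lambda v'_f-\zeta_f|=g_f^2/|\sigma_f|\le4r^4$, and $\Im\zeta_f=\Im\sigma_f|\lambda v'_f-\zeta_f|^2/g_f^2\ge1/(4r^6)$. Also $\gamma_f\ge1/r$.

In any configuration, define
\[
\beta_{eb}=\Im\sigma_e\,|G_{a_eb}G_{ba_e}|,\qquad Z_e=p\sum_{b\text{ very good}}q_b\beta_{eb}.
\]
A typical lead $f$ at $b$ has $|\sigma_f|\le r^3$. Adding it multiplies $G_{a_eb}$ and $G_{ba_e}$ by $1-\Delta_bG^{\rm new}_{bb}$, whose modulus is at most $Ctr$. Thus $|\alpha_{ef}|\le t^3\beta_{eb}$, with $\beta_{eb}$ computed without $f$. By Mecke's formula,
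\begin{equation}\label{Z}
\langle Z_e\rangle\ge t^{-3}\fa/2\ge t^{-4}.
\end{equation}

\smallskip
\emph{Step 3: pairs of vertices.} Call two very good vertices $b,b'$ \emph{compatible} if $b\ne b'$ and $|G_{bb'}G_{b'b}|\le t^{15}$. By \eqref{ward}, $\beta_{eb'}\le\Im G_{b'b'}\le t$ for every good $b'$. So for very good $b$, the vertices not compatible with $b$ contribute at most $pt+t\,Y_b\,t^{-15}\le2t^{-6}$ to $Z_e$. By \eqref{Z} and Jensen's inequality,
\begin{equation}\label{pairs}
\Big\langle p^2\sum_{b,b'\text{ compatible}}q_bq_{b'}\beta_{eb}\beta_{eb'}\Big\rangle\ge\langle Z_e^2\rangle-2t^{-6}\langle Z_e\rangle\ge t^{-8}/2 .
\end{equation}

\smallskip
\emph{Step 4: two leads.} Make independent standard insertions $f,f'$ at compatible vertices $b,b'$, and let $a=a_e$. The resolvent identity gives
\[
G^{\rm new}_{ab}=\frac{G_{ab}+\Delta_{b'}(G_{ab}G_{b'b'}-G_{ab'}G_{b'b})}{(1+\Delta_bG_{bb})(1+\Delta_{b'}G_{b'b'})-\Delta_b\Delta_{b'}G_{bb'}G_{b'b}} .
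\]
The denominator is at most $Ct^{17}$ in modulus. The numerator is an affine function of $\Delta_{b'}$, with value $G_{ab}$ at zero. If its modulus is less than $t^{-2}|G_{ab}|$, then this function has a root, and $\Delta_{b'}$ lies within distance $2t^{-2}|\Delta_{b'}|\le C/t$ of the root. This has conditional probability at most $C/t$, because $v_{b'}$ has a bounded density.

The same applies to $G_{ba}$, $G_{ab'}$ and $G_{b'a}$. With \eqref{insert}, we conclude that $|\alpha_{ef}||\alpha_{ef'}|\ge t^{-C}\beta_{eb}\beta_{eb'}$ with conditional probability at least $1/2$. The lemma follows from \eqref{pairs} and Mecke's formula for the pair $f,f'$.
\end{proof}

\subsection{Summing up}
For large $C_*$, Lemmas \ref{lem:phase} and \ref{lem:branch} contradict \eqref{contra}. This proves \eqref{abound}.

Let $k(\zeta)=\Im\zeta/|\zeta+\ii|^2$ and $\gamma=\eta|\dot\zeta|/\Im\zeta$. If $v_a,v'_e,g_e\in[1,2]$, then \eqref{T} gives $T_e\ge c\,k(\zeta_e)k(\zeta^-_e)$. By independence, the bound $\gamma\le1$ and self-consistency,
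\[
\fa\ge c\sum_Q\frac{|Q|}N\,\nu_Q(k\gamma)\,\nu_Q(k)\ge c\Big(\frac1N\sum_a\E\,k(\zeta_a)\gamma_a\Big)^2 .
\]
Next, $\eta|\dot m_a|=\eta|\dot\zeta_a|/|\lambda V_a-\zeta_a-\ii|^2\le1$, and $|\zeta_a+\ii|\le(1+\lambda|V_a|)\,|\lambda V_a-\zeta_a-\ii|$. Therefore
\[
\eta|\dot m_a|\le(\eta|\dot m_a|)^{1/2}\le(1+\lambda|V_a|)\,(k(\zeta_a)\gamma_a)^{1/2}.
\]
The Cauchy--Schwarz inequality gives $N^{-1}\sum_a\E\,\eta|\dot m_a|\le C\varrho^{1/2}\fa^{1/4}$. Proposition \ref{pro:cav} now follows from \eqref{abound}.\qed

\section{Proof of Theorem \ref{thm:key}}\label{s:key}

Fix $z_0=E+\ii\eta$, and set
\[
\kappa=\frac{2d-s}s\in(0,1),\qquad\Theta=\min(\eta^{-\kappa},N\eta).
\]
Since $\eta|\dot m_a|\le1$, we may assume that $\Theta$ is larger than any given constant. In particular $\eta\le1/\Theta$.

Let $R=\min(L,\lceil\eta^{-2/s}\rceil)$. Partition $\Lambda$ into rectangular boxes with side lengths in $[R,2R)$, and let each cell consist of all the indices over one box. With $n=MR^d$ we have $|Q|\ge n$ and $n\eta\ge\Theta$. For distinct $a,b$ in a cell $Q$, \eqref{profile} gives
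\[
|Q|\,p_{ab}\ge\varepsilon2^{-s}R^{d-s}\ge c\,\eta^{1-\kappa}\ge c\,\eta\Theta .
\]
Take $p=\eta\Theta^\vartheta$, with a small constant $0<\vartheta\le1/2$. Then \eqref{cells} holds for all $z$ in the disc $|z-z_0|\le\eta/2$, with $\omega\le C\Theta^{-1/2}$ and $p\le\Theta^{-1/2}$. If $\vartheta$ is small enough, the bounds in Proposition \ref{pro:lift} and \eqref{liftder} are at most $CNK\Theta^{-c}$ and $C\Theta^{-c}$ respectively, throughout the disc. The same lift is used for all these $z$.

Let $\mathcal A$ denote the average over the circle $|z-z_0|=\eta/2$. For an analytic function $m$ with $|m|\le1$ on the disc, put
\[
\Psi(m)=\mathcal A|m|^2-|m(z_0)|^2=\mathcal A|m-m(z_0)|^2 .
\]
By Parseval's identity, and by integration along the radii,
\begin{equation}\label{parseval}
\frac{\eta^2}4|\dot m(z_0)|^2\le\Psi(m)\le\eta\int_0^1\mathcal A\big|\dot m\big(z_0+\xi(z-z_0)\big)\big|\,\dd\xi .
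\end{equation}
The sum $\sum_x\Psi(m_x)$ equals $\mathcal AF-F(z_0)$. Hence Proposition \ref{pro:lift} gives, for every $K$,
\[
\frac1N\sum_a\E\Psi(m_a)\le\frac1{NK}\sum_x\E_1\Psi(m_x)+C\Theta^{-c}.
\]
Let $K\to\infty$. By the upper bound in \eqref{parseval}, by \eqref{liftder} and by Fatou's lemma, the upper limit of the right side is at most $C\Theta^{-c}$. The lower bound in \eqref{parseval} then yields \eqref{key}.\qed

\section{Further comments}\label{s:com}

\noindent$\bullet$ (On the restriction $s<2d$) The proof needs the number of bonds between neighboring boxes of side $R$, which is of order $R^{2d-s}$, to diverge. The constants blow up as $\varepsilon\downarrow0$, so nothing follows for $\varepsilon=0$. Any proof for strictly finite range in $d\ge3$ has to use the dimension in another way. In $d=2$ at weak disorder, the left side of \eqref{key} is expected to stay of the order of the inverse conductance over exponentially many length scales.

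\smallskip
\noindent$\bullet$ (On the behavior at the edge) For real $E\notin\cD$, Theorem \ref{thm:cont} gives $\E(\Im\bG_{aa}(E+\ii\eta))^{1/2}\le C\eta^c$, while $\E\Im\bG_{aa}\ge c$ as in the proof of Theorem \ref{thm:vec}. H\"older's inequality then shows that $\E(\Im\bG_{aa})^2\ge c\,\eta^{-c}$, with constants that may depend on $A$, $M$ and $E$. So the moments of the local density of states diverge like a power of $\eta$ at every mobility edge, as the multifractal picture predicts \cite{EM}. We do not determine the exponents, and we do not prove that the states at the edge are more extended than localized ones.

\smallskip
\noindent$\bullet$ (On other order parameters) Our order parameter is the typical local density of states. We do not prove that the conductivity is continuous, nor that the spectrum is pure point everywhere in the interior of $\R\setminus\cD$.

\end{document}
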